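# Stable sheaves of least discriminant on projective 3-space: a self-similar Bogomolov inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Bogomolov inequality for semistable sheaves of any rank on $\mathbb P^3$. Its graph is an explicit curve containing infinitely many projective copies of itself. The inequality is sharp on a self-similar family of intervals and on a Cantor set. We classify the sheaves attaining it on this family. They are iterated syzygy bundles of Kronecker modules, so their generating functions of Euler characteristics can be computed in closed form. We also show that on every Fano 3-fold of Picard rank one, the points where the sharp Bogomolov bound is not differentiable have a closure of Hausdorff dimension greater than $1/3$.

## 1. Introduction

Let $X$ be a smooth complex projective 3-fold with $\operatorname{Pic}X=\mathbb ZH$. Write $\mathcal M(r,c_1,c_2,c_3)$ for the moduli space of $\mu$-stable torsion free sheaves, and set
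$$\mathsf Z_{r,c_1,c_2}(q)=\sum_{c_3}e(\mathcal M(r,c_1,c_2,c_3))\,q^{c_3}.$$
Gholampour, Kool and Young [GKY] study this series in rank 2 on toric 3-folds. Their structure theorem applies when $c_2$ is as small as possible. In higher rank one must first find that smallest value. This is the problem of the sharp Bogomolov inequality. Put
$$\Delta(E)=\frac{\mu(E)^2}{2}-\frac{\operatorname{ch}_2(E)}{\operatorname{rk}E},\qquad 
\delta(x)=\lim_{\epsilon\to0}\ \inf\{\Delta(E): E\ \mu\text{-semistable},\ |\mu(E)-x|<\epsilon\}.$$

On $\mathbb P^2$, Drézet and Le Potier [DLP] solved the existence problem for stable sheaves in terms of exceptional bundles. On 3-folds much less is known. Macrì [Mac] proved the inequality of Bayer–Macrì–Toda [BMT] for $\mathbb P^3$. Li [Li1] extended it to Fano 3-folds of Picard rank one and improved the classical Bogomolov inequality on them. Schmidt [Sch] found sharp bounds on $\mathbb P^3$ in low rank. Exceptional bundles on $\mathbb P^3$ are studied in [Gou, Liu]. They have $\Delta=(1-r^{-2})/4$, which is at least $2/9$ unless $r=1$. We are mainly concerned with slopes at which $\delta$ drops below the values allowed for exceptional bundles.

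### *Part I: The inequality*

Let $X=\mathbb P^3$. We draw a class $(r,c,e)=(\operatorname{ch}_0,\operatorname{ch}_1,\operatorname{ch}_2)$ as the point $\Pi=(c/r,e/r)$ of the plane. For $n\ge2$, define
$$S_n(r,c,e)=\Big(\big(\tbinom{n+3}3-2\big)r+\tfrac{n(n+4)}2c+ne,\ \ -nr-c,\ \ -\tfrac{n^2}2r-nc-e\Big).$$
If $F$ is acyclic (that is, $H^*(F)=0$) and 1-regular, then $S_n$ takes the class of $F$ to that of
$$S_nF:=\ker\big(H^0(F(n))\otimes\mathcal O\to F(n)\big).$$
In particular $M_d:=S_{d+1}\mathcal O(-1)$ is the syzygy bundle of $\mathcal O(d)$.

Given a path $\Gamma$ from $\mathcal O(-1)$ to $\mathcal O$, let $\mathfrak S\Gamma$ be the path
$$\mathcal O(-1)\to M_1-\mathcal O\to M_1\xrightarrow{S_2\Gamma}M_2-\mathcal O\to M_2\xrightarrow{S_3\Gamma}M_3-\mathcal O\to M_3\xrightarrow{S_4\Gamma}\cdots\to\mathcal O ,$$
where the unlabelled arrows are line segments. Let $\Gamma_0$ be the segment from $\mathcal O(-1)$ to $\mathcal O$. We will see that the paths $\mathfrak S^k\Gamma_0$ are graphs of a decreasing sequence of functions on $[-1,0]$. Their limit $\Psi$ is continuous, and its graph is fixed by $\mathfrak S$.

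For a word $\mathbf n=(n_1,\dots,n_m)$ of integers $\ge4$, put $S_{\mathbf n}=S_{n_1}\cdots S_{n_m}$. Let $I$ be the part of the line $y=-\frac32x-1$ with $-\frac{3-\sqrt3}2\le x\le-\frac12$.

**Theorem A.** *Every $\mu$-semistable sheaf $E$ on $\mathbb P^3$ with $-1\le\mu(E)\le0$ satisfies*
$$\operatorname{ch}_2(E)/\operatorname{rk}E\le\Psi(\mu(E)).$$
*Moreover, $\delta(x)=x^2/2-\Psi(x)$ whenever $x$ is the abscissa of a point in the closure of $\bigcup_{\mathbf n}S_{\mathbf n}(I\cup\{\mathcal O(-1)\})$.*

Since $\delta(x+1)=\delta(x)=\delta(-x)$, this gives a bound at every slope.

### *Part II: Extremal sheaves*

Let $K(k,l)$ be the moduli space of King-stable Kronecker modules $\mathcal O(-2)^k\to\mathcal O(-1)^l$. It is non-empty exactly when $k^2+l^2-4kl\le1$ [Kac, Kin]. Let $M(q)=\prod_{j>0}(1-q^j)^{-j}$.

**Theorem B.** *Let $0\le3k<l$ and $k^2+l^2-4kl\le1$, and let $\mathbf n$ be a non-empty word. Let $r,c_1,c_2$ be the invariants of the class $S_{\mathbf n}(l\,\mathcal O(-1)-k\,\mathcal O(-2))$. Then $c_2$ is minimal among $\mu$-semistable sheaves with this rank and first Chern class. The map $\phi\mapsto S_{\mathbf n}(\operatorname{coker}\phi)$ is a bijection from $K(k,l)$ to the $\mu$-stable reflexive sheaves with these invariants. All of them are locally free and have the same third Chern class $c_3$, and*
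$$\mathsf Z_{r,c_1,c_2}(q)=e(K(k,l))\;q^{c_3}\,M(q^{-2})^{4r}.$$

For example, in rank $936$ with $c_1=-92$ the least second Chern class is $4450$. The only stable reflexive sheaf attaining it is $S_5M_3$.

The phenomenon is not special to $\mathbb P^3$.

**Theorem C.** *Let $X$ be a smooth Fano 3-fold of Picard rank one. There is an $N$ such that, for all $n_1,\dots,n_m,d>N$, the bundle $S_{n_1}\cdots S_{n_m}M_d$ is $\mu$-stable and attains $\delta$. It is the only $\mu$-stable reflexive sheaf with its slope and discriminant. The closure of the set where $\delta$ is not differentiable has Hausdorff dimension greater than $1/3$.*

These results do not determine $\delta$ at every slope, and $\Psi$ is not sharp everywhere.

We use tilt stability. Arguing with a counterexample of least discriminant is due to [BMS] and [Li1], and the use of the wall through $\mathcal O$ to bound sections follows [Li2]. The first iterate $\mathfrak S\Gamma_0$ is within reach of those methods, and the semistability of $M_d$ goes back to Flenner [Fle]. The new step is Proposition 3.3. It converts any suitable bound on $\operatorname{ch}_2$ into a bound on $\operatorname{ch}_3$ along large walls, without loss. That bound gives a better bound on $\operatorname{ch}_2$, so the process can be repeated.

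**Notation.** We write $v=(r,c,e,f)$ for a Chern character, $\bar v=(r,c,e)$, and $\overline\Delta=c^2-2re$. For real $t$, $\mathcal O(t)$ denotes the class $e^{tH}$ or its point on the parabola $y=x^2/2$. We write $\mathrm{pt}$ for the class of a point. For a point $\xi$ of the plane, $\xi^\sharp$ is the rank one class over $\xi$ with $\chi(\xi^\sharp)=0$. Thus
$$S_n\xi=\chi(\xi^\sharp(n))\,\mathcal O-\xi(n).$$
Until Section 5, $X=\mathbb P^3$ and $\chi=r+\frac{11}6c+2e+f$.

# *Part I: The inequality*

## 2. Tilt stability

Each point $(x,y)$ of $U=\{y>x^2/2\}$ defines the slope $(e-yr)/(c-xr)$ on the tilted heart $\operatorname{Coh}^x(X)$. These are the coordinates of [FT]. A *wall* is a line $\ell$ meeting $U$. It cuts the parabola at $\mathcal O(t_1)$ and $\mathcal O(t_2)$, where $t_1<t_2$.

A non-zero object $F$ is *$\ell$-semistable* if it is tilt semistable at the points of $\ell\cap U$, with slope equal to the gradient of $\ell$. Then
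$$v(F)=\beta\,\mathcal O(t_2)-\alpha\,\mathcal O(t_1)+\gamma\,\mathrm{pt},\qquad \alpha,\beta\ge0. \tag{1}$$
The walls through $\bar v(F)$ are disjoint in $U$. We call the higher ones *outer* and the lower ones *inner*. If $r>0$ they lie to the left of $\Pi(F)$, and if $r<0$ to the right. We use the following facts from [BMT] and [BMS, §§2–4, Appendix B].

**(T1)** The set of walls on which $F$ is semistable is closed. Suppose $F$ is $\ell$-semistable, but is not semistable on nearby walls on one side. We then say that $F$ is *destabilized along $\ell$*. Its Harder–Narasimhan factors on that side are $\ell$-semistable and have smaller $\overline\Delta$. Their classes $\bar v$ are not all proportional.

**(T2)** If $E$ is $\mu$-stable and reflexive, then $E$ and $E[1]$ are semistable on all sufficiently outer walls. Conversely, let $F$ be semistable on all sufficiently outer walls. If $r>0$, it is a $\mu$-semistable sheaf. If $r<0$, then $\mathcal H^{-1}(F)$ is $\mu$-semistable and reflexive, and $\dim\mathcal H^0(F)\le1$.

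**(T3)** Line bundles and their shifts are tilt stable. By Serre duality, if $F$ is $\ell$-semistable and $m$ is an integer with $m-4<t_1<t_2<m$, then $H^j(F(-m))=0$ for $j\ne1$. In particular $\chi(F(-m))\le0$.

**(T4)** In (1) we have $\gamma\le0$. If $\gamma=0$ and $\alpha\beta>0$, then $F$ is unstable on all inner walls. This is the theorem of [Mac], in the quadratic form of [BMS, Theorem 4.2].

We also use that a $\mu$-semistable reflexive sheaf with $c=e=0$ on a simply connected $X$ is trivial [Sim, Theorem 2].

**Lemma 2.1.** *Let $F$ be $\ell$-semistable of non-zero rank, and let $\mathcal O(t)$ be the endpoint of $\ell\cap U$ nearest to $\Pi(F)$. There is a $\mu$-stable reflexive sheaf $E$ such that $\Pi(E)$ is on or above $\ell$, $\mu(E)$ lies between $t$ and $\mu(F)$, and $\overline\Delta(E)\le\overline\Delta(F)$. If $F$ is destabilized along $\ell$, we can arrange $\mu(E)\neq\mu(F)$ and $\overline\Delta(E)<\overline\Delta(F)$.*

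*Proof.* We use induction on $\overline\Delta$. Suppose $F$ is destabilized along $\ell$ or along an outer wall. By (1) and (T1), some factor has rank of the same sign and lies strictly nearer to $U$ on that wall. Apply the induction hypothesis to this factor.

Otherwise (T2) gives a $\mu$-semistable sheaf at, or vertically above, $\Pi(F)$. Take the reflexive hull of a Jordan–Hölder factor with largest $e/r$. ∎

## 3. Iterating a Bogomolov inequality

### 3.1. Admissible graphs

Let $W=2\mathcal O(-1)-\mathcal O(-2)$, which is the point $(0,-1)$. Let $\nabla$ be the triangle with vertices $\mathcal O(-1),W,\mathcal O$.

A continuous graph $\Gamma$ over $[-1,0]$, from $\mathcal O(-1)$ to $\mathcal O$, is *admissible* if the following hold as $p$ moves to the right along $\Gamma$:

* **(A1)** the gradient of the line through $\mathcal O(-2)$ and $p$ does not decrease;
* **(A2)** the gradient of the line through $p$ and $\mathcal O$ does not decrease.

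Such a graph lies in $\nabla$. If $q\in\Gamma$ lies to the right of $p\in\Gamma$, then as classes
$$q\equiv u\,\mathcal O-u'\,\mathcal O(-2)\pmod p,\qquad u,u'\ge0 \text{ not both zero}.\tag{2}$$

Lines from $\mathcal O(-2)$ to $\nabla$ have gradient in $[-\frac32,-1]$. Hence a line joining $p\in\Gamma$ to a point of $\overline U$ with $x<-2$ lies strictly above $\Gamma$ to the left of $p$, and strictly below it to the right.

We call $\Gamma$ a *bound* if no $\mu$-semistable sheaf lies strictly above it. By Bogomolov's inequality, $\Gamma_0$ is an admissible bound.

**Lemma 3.1.** *If $\Gamma$ is admissible, so is $\mathfrak S\Gamma$. The operator $\mathfrak S$ preserves the order of graphs.*

*Proof.* The line through $S_np$ and $\mathcal O$ has gradient $n$ plus the gradient of the line through $\mathcal O(-n)$ and $p$. Along $\Gamma$ this rises from $(n-1)/2$ to $n/2$. On the segment from $M_n-\mathcal O$ to $M_n$ it equals $n/2$. On the first segment it rises from $-1/2$ to $1/2$. This proves (A2).

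The first segment lies on a line through $\mathcal O(-2)$. For (A1) it therefore suffices to show that each $S_n\Gamma$ moves to the right with gradient at least $-1$. The path $S_2\Gamma$ is a segment of gradient $-1$.

For $n\ge3$, the map $S_n$ has positive rank on the triangle with vertices $\mathcal O(-2),W,\mathcal O$. Let $p,q$ be as in (2). Then $q$ is a convex combination of $p$, $\mathcal O$, and the point where the line through $\mathcal O(-2)$ and $p$ meets the side $W\mathcal O$. So the vector from $S_np$ to $S_nq$ is a non-negative combination of the images of the two sides $\mathcal O(-2)W$ and $W\mathcal O$. Both images point to the right. Their gradients are
$$\frac{n^2-3n-9}{4n+6}\qquad\text{and}\qquad\frac n2-\frac{\binom{n+3}3-2}{n^2},$$
and both are at least $-1$.

Since $S_n\nabla$ tends to $\mathcal O$, the graph $\mathfrak S\Gamma$ is continuous at $0$. Finally, $\det S_n=\binom{n-1}3$. So $S_2\Gamma$ and $S_3\Gamma$ are segments independent of $\Gamma$, and $S_n$ preserves orientation for $n\ge4$. This gives the last assertion. ∎

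The iterates $\mathfrak S^k\Gamma_0$ therefore decrease. They are equicontinuous away from $0$ by (A1) and (A2), and at $0$ because $S_n\nabla$ tends to $\mathcal O$. So the graph of $\Psi$ is admissible and fixed by $\mathfrak S$.

**Lemma 3.2.** *Let $\Gamma$ be admissible, and let $\Pi(F)\ne\mathcal O$ lie on or above $\Gamma$. Suppose $F$ is destabilized along a wall, and that either $r>0$ and $t_1<-2$, or $r<0$ and $t_1<0<t_2$. Then some $\mu$-stable reflexive sheaf with smaller $\overline\Delta$ lies strictly above $\Gamma$.*

*Proof.* In the first case $t_2\ge-1$, and by (A1) the wall is strictly above $\Gamma$ over $[t_2,\mu(F))$. In the second case, (A2) shows that it is strictly above $\Gamma$ over $(\mu(F),t_1]$. Apply Lemma 2.1. ∎

### 3.2. A bound on the third Chern character

**Proposition 3.3.** *Let $\Gamma$ be an admissible bound and let $n\ge4$. Let $L$ be a convex combination of the Chern characters $\mathcal O(-n)$ and $\mathcal O(-4)$. Let $\xi\in\Gamma\smallsetminus\{\mathcal O\}$, and let $\ell$ be the wall through $L$ and $\xi$. For an $\ell$-semistable object $F$, write*
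$$v(F)=\beta\,\xi^\sharp-\alpha L+\gamma\,\mathrm{pt}.$$
*Then $\alpha,\beta\ge0$ and $\gamma\le0$. If $L=\mathcal O(-n)$ and $\gamma=0$, then $F$ has a filtration whose factors are $\ell$-semistable with $\gamma=0$ and $\alpha\beta=0$.*

*Proof.* The wall has $-n\le t_1\le-4$ and $-1\le t_2<0$. We have $\beta\geq0$ because $c-xr\ge0$ at the abscissa $x$ of $L$. If $\alpha<0$, then $F$ has positive rank and lies to the left of $\xi$. Lemma 2.1 would then give a sheaf strictly above $\Gamma$. So $\alpha\ge0$.

Define linear functionals $\lambda_0,\lambda_1$ on Chern characters by
$$\lambda_j(\mathcal O(x))=x^j(x+n)(x+4),$$
and put $s=\lambda_1/\lambda_0$. Both functionals vanish on every possible $L$. Moreover $\lambda_0(\mathrm{pt})=0$ and $\lambda_1(\mathrm{pt})=6$. The functional $\lambda_0$ is positive on $\mathcal O(-2)$ and on $\nabla$, and
$$s(\mathcal O(-2))=-2,\quad s(\mathcal O(-1))=-1,\quad s(W)=-\frac{n+1}{2n-1},\quad s(\mathcal O^\sharp)=-\frac3{2n}.$$
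For $p\in\nabla\smallsetminus\{\mathcal O\}$, the functional $\lambda_1-s(p^\sharp)\lambda_0$ is therefore positive on $\mathcal O^\sharp$ and negative on $\mathcal O(-2)$. By (2), $s(\xi^\sharp)$ is strictly increasing along $\Gamma$. When $\beta>0$ we also have
$$s(v(F))-s(\xi^\sharp)=\frac{6\gamma}{\beta\lambda_0(\xi)}.\tag3$$

Suppose that $\gamma>0$ for some $F,L,\xi$, and choose such a triple with $\overline\Delta(F)$ minimal. If $\beta=0$, then $L$ lies on the parabola, which contradicts (T4). So $\beta>0$.

Move the wall inward. Then $L$ moves to the right, and $\xi$ stays fixed or moves to the left. By (3), $\gamma$ stays positive. Continue until $L=\mathcal O(-4)$ or $\xi=\mathcal O(-1)$. The object $F$ is not destabilized along any of these walls, including the last. Otherwise one of its factors would be a smaller counterexample.

*Case 1: $L=\mathcal O(-4)$.* Apply (T3) with $m=0$ on a slightly inner wall. It gives $0\ge\chi(F)=\alpha+\gamma$, a contradiction.

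*Case 2: $\xi=\mathcal O(-1)$.* Write $L=u\,\mathcal O(t_1)+u'\mathcal O(-1)+\gamma_0\,\mathrm{pt}$. The functional with values $(x-t_1)(x+1)(x+4)$ on $\mathcal O(x)$ vanishes on $\mathcal O(-4)$ and is non-positive on $\mathcal O(-n)$. Hence $\gamma_0\le0$. Now (T4) gives $\gamma\le\alpha\gamma_0\le0$, a contradiction.

This proves $\gamma\le0$.

Finally, let $L=\mathcal O(-n)$, $\gamma=0$ and $\alpha\beta>0$. Then $F$ is unstable on nearby inner walls. If $n=4$, this follows from the calculation in Case 1. If $\xi=\mathcal O(-1)$, it follows from (T4). Otherwise $\xi$ moves strictly to the left, so (3) would make $\gamma$ positive. The Harder–Narasimhan factors of $F$ have $\gamma\le0$ with sum zero, so each has $\gamma=0$. Induction on $\overline\Delta$ gives the filtration. ∎

### 3.3. Back to the second Chern character

**Proposition 3.4.** *If $\Gamma$ is an admissible bound, so is $\mathfrak S\Gamma$.*

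*Proof.* Suppose not. Choose a $\mu$-stable reflexive sheaf $E$ strictly above $\mathfrak S\Gamma$ with $\overline\Delta(E)$ minimal. By (T2) and Lemma 3.2, $E$ is semistable on its walls with $t_1<-2$, and $E[1]$ is semistable on its walls with $t_1<0<t_2$. Apply (T3) on the wall with $t_1=-5/2$. This gives
$$H^j(E)=H^j(E(-1))=0\qquad(j\ne1).\tag4$$
Let $d/2$ be the gradient of the line through $\Pi(E)$ and $\mathcal O$.

*Case 1: $d<1$.* The object $E[1]$ is semistable on a wall with $-1\le t_1<t_2<1$. Together, (T3) and (4) give $H^*(E(-1))=0$. Hence
$$0\ge\chi(E)=\chi(E)-\chi(E(-1))=r+\tfrac32c+e.\tag5$$
So $\Pi(E)$ is on or below the lower side of $\nabla$, a contradiction.

*Case 2: $n-1\le d<n$ with $n\ge2$.* By (T1), $E[1]$ is semistable on the wall with endpoints $\mathcal O$ and $\mathcal O(d)$. After twisting by $\mathcal O(-n)$, this wall meets $\Gamma$ at a point $\xi\neq\mathcal O$. Write
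$$v(E(-n)[1])=\beta\,\xi^\sharp-\alpha\,\mathcal O(-n)+\gamma\,\mathrm{pt},$$
where $\beta>0$. For $n\ge4$, Proposition 3.3 gives $\gamma\le0$. For $n=2,3$, we have $\gamma=\chi(E(-n)[1])$, which is non-positive by (T3). Since $\chi(E)=\alpha-\beta\chi(\xi^\sharp(n))-\gamma$, we obtain
$$\bar v(E)=\beta\,S_n\xi+(\chi(E)+\gamma)\,\mathcal O,\qquad\chi(E)\le0,\quad\gamma\le0.\tag6$$
Thus $\Pi(E)$ lies on the ray from $\mathcal O$ through $S_n\xi$, at or beyond $S_n\xi$. By (A2) it is on or below $\mathfrak S\Gamma$, a contradiction. ∎

Iterating Proposition 3.4 proves the inequality of Theorem A.

**Remark 3.5.** Once $\mathfrak S\Gamma$ is known to be a bound, Lemma 3.2 gives the same semistability statements for every $\mu$-stable reflexive sheaf $E$ with $\Pi(E)\in\mathfrak S\Gamma\smallsetminus\{\mathcal O\}$. So the conclusions of the two cases, including (4)–(6), hold for such $E$.

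# *Part II: Extremal sheaves*

## 4. Equality and Euler characteristics

Let $\Gamma$ now be the graph of $\Psi$. For $\xi\in\Gamma$, let $\mathcal N(\xi)$ be the set of isomorphism classes of $\mu$-stable reflexive sheaves with $\Pi=\xi$. We use the following observation twice.

> $(*)$ Suppose all members of $\mathcal N(\xi)$ are acyclic. Then a $\mu$-semistable sheaf with $\Pi=\xi$ and $\chi=0$ has all its Jordan–Hölder factors in $\mathcal N(\xi)$.

Indeed, since $\Gamma$ is a bound, the factors and their reflexive hulls all lie over $\xi$. So each factor has finite colength in an acyclic sheaf. These colengths add up to $-\chi=0$.

### 4.1. Kronecker modules

**Proposition 4.1.** *Let $\xi$ be a rational point on the first segment of $\Gamma$ with abscissa less than $-1/2$. Then $\mathcal N(\xi)$ consists exactly of the cokernels of the stable Kronecker modules $\mathcal O(-2)^k\to\mathcal O(-1)^l$ lying over $\xi$. These maps are injective, and their cokernels are acyclic and 1-regular.*

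*Proof.* Let $E\in\mathcal N(\xi)$. Here $d<1$ and equality holds in (5). So $E$ and $E(-1)$ are acyclic. By Beilinson's theorem, $E$ lies in $\langle\mathcal O(-2),\mathcal O(-1)\rangle$, which is the derived category of the Kronecker quiver with four arrows. Being indecomposable, $E$ is a shifted module. Its class shows that it is the cokernel of an injective map.

Conversely, regard a stable module as a complex $F$ in degrees $-1,0$. It is semistable on the wall $\ell$ with endpoints $\mathcal O(-2)$ and $\mathcal O(-1)$. Suppose it is destabilized on the outer side. By (T3), each factor $D$ has $\chi(D)\le0$ and $\chi(D(-1))\le0$. Both sets of numbers add up to zero, so (T3) shows that $D$ and $D(-1)$ are acyclic. The factors are therefore Kronecker modules. The first is a submodule with larger $k/l$, which contradicts stability.

By Lemma 3.2, $F$ is not destabilized on any outer wall. So it is a $\mu$-semistable sheaf. By $(*)$ and the first paragraph, its Jordan–Hölder factors are modules over $\xi$. Stability of the module leaves only one factor.

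Finally, a member of $\mathcal N(\xi)$ is tilt semistable just outside $\ell$, so its module is semistable. The stable factors of that module give a filtration by sheaves of equal slope. Hence the module is stable. ∎

### 4.2. Syzygy bundles

**Proposition 4.2.** *Let $\xi\in\Gamma\smallsetminus\{\mathcal O\}$ and $n\ge4$. Suppose all members of $\mathcal N(\xi)$ are acyclic and 1-regular. Then $S_n$ gives a bijection $\mathcal N(\xi)\to\mathcal N(S_n\xi)$. The members of $\mathcal N(S_n\xi)$ are locally free, acyclic and 1-regular.*

*Proof.* Let $F,F'\in\mathcal N(\xi)$. A reflexive sheaf on a smooth 3-fold has homological dimension at most one, so $S_nF$ is locally free. Its defining sequence shows that it is acyclic and 1-regular. Serre duality gives $\operatorname{Ext}^{\le1}(F'(n),\mathcal O)=0$. Therefore
$$\operatorname{Hom}(S_nF',S_nF)=\operatorname{Ext}^1(F'(n),S_nF)=\operatorname{Hom}(F',F).\tag7$$

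Let $\ell$ be the wall through $\mathcal O$ and $\xi(n)$. We use the coordinates $\alpha,\beta,\gamma$ of Proposition 3.3, twisted by $\mathcal O(n)$. By Lemma 3.2, every $F(n)$ is $\ell$-semistable.

*Step 1: an $\ell$-semistable object with $\gamma=0$ has a filtration whose factors are $\mathcal O[1]$ or $F(n)$, with $F\in\mathcal N(\xi)$.* By Proposition 3.3 we may assume $\alpha\beta=0$. If $\beta=0$, the object is semistable on all outer walls and has the Chern character of $\mathcal O^\alpha[1]$. By (T2) and Bogomolov's inequality, its $\mathcal H^{-1}$ has $c=e=0$ and so is trivial. Its $\mathcal H^0$ then vanishes. If $\alpha=0$, Lemma 3.2 and (T2) show that the object is a $\mu$-semistable sheaf. Apply $(*)$ to its twist by $\mathcal O(-n)$.

*Step 2: every $E\in\mathcal N(S_n\xi)$ receives a non-zero map from some $S_nF$.* By Remark 3.5, $E[1]$ is $\ell$-semistable. Equation (6) gives $\chi(E)=\gamma=0$, so $E$ is acyclic by (4). Since $H^0(E)=0$, the first factor in Step 1 is not $\mathcal O[1]$. Hence
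$$\operatorname{Hom}(S_nF,E)=\operatorname{Hom}(F(n),E[1])\neq0$$
for some $F$.

*Step 3: $E=S_nF$ is $\mu$-stable.* The object $E[1]$ is an extension of copies of $\mathcal O[1]$ by $F(n)$. So it is $\ell$-semistable with $\gamma=0$ and $\chi=0$.

Just outside $\ell$, tilt slopes are ordered by $\alpha/\beta$. If $E[1]$ were destabilized there, its first factor $D$ would have $\gamma=0$ and $\chi(D)<0$. By Step 1, the hypercohomology of $D$ lies in degrees $-1$ and $0$. Thus $\operatorname{Hom}(\mathcal O[1],D)\ne0$, which contradicts $H^0(E)=0$.

Lemma 3.2 excludes all further outer walls, so $E$ is $\mu$-semistable. Its first Jordan–Hölder factor $E_1\subset E$ belongs to $\mathcal N(S_n\xi)$. Step 2 gives a non-zero map $S_nF'\to E_1\subset E$. By (7) the composite is an isomorphism, so $E_1=E$.

The map in Step 2 is now a non-zero map between stable reflexive sheaves of equal slope, so it is an isomorphism. This proves surjectivity. Injectivity follows from (7). ∎

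*Proof of Theorems A and B.* Propositions 4.1 and 4.2 give the bijection of Theorem B. The class determines $(k,l)$ because $S_n$ is invertible for $n\ge4$. The points in question lie on $\Gamma$, so $c_2$ is minimal. Acyclicity determines $c_3$.

Every $\mu$-stable sheaf with these $r,c_1,c_2$ has finite colength $j$ in its reflexive hull $E$, and its third Chern class is $c_3(E)-2j$. The double dual map is constructible, as in [GKY, §1]. For a bundle $E$ of rank $r$, one has [GK]
$$\sum_je(\operatorname{Quot}(E,j))\,q^j=M(q)^{r\,e(X)}.$$
The bijection from $K(k,l)$ is a morphism, so it preserves Euler characteristics. This gives the formula for $\mathsf Z$.

Every rational point in the interior of $I$ comes from a pair $(k,l)$ with $k^2+l^2-4kl<0$. The equality in Theorem A follows from the continuity of $\Psi$ and the definition of $\delta$. ∎

## 5. Applications to Fano 3-folds

Let $X$ be Fano with $\operatorname{Pic}X=\mathbb ZH$ and $K_X=-iH$. Normalize $\operatorname{ch}_j$ as $H^{3-j}\operatorname{ch}_j/H^3$. By Riemann–Roch,
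$$\chi(\mathcal O(x))=1+x(Ax^2+Bx+C),\qquad A,B,C>0.$$
Facts (T1)–(T4) hold with $4$ replaced by $i$. For (T4) this is the main theorem of [Li1].

Put $x_0=-1$ if $i\ge2$, and $x_0=-1/2$ if $i=1$. Then $\chi(\mathcal O(x_0))=0$. Fix $x_1\in(-i,x_0)$. Define $\nabla$ and admissible graphs over $[x_0,0]$ as before, with $\mathcal O(x_1),\mathcal O(x_0)$ in place of $\mathcal O(-2),\mathcal O(-1)$. Lemma 3.2 holds with $x_1$ in place of $-2$. Define $S_n$ by the formula in the Notation, and put $M_d=\chi(\mathcal O(d))\mathcal O-\mathcal O(d)$ for real $d$.

### 5.1. The inequality

Proposition 3.3 holds for $n\gg0$, with $\mathcal O(-i)$ in place of $\mathcal O(-4)$. Only the monotonicity of $s$ needs a new argument. We have $\lambda_0/n\to c+ir$, which is positive on $\nabla$. The level sets of $\xi\mapsto s(\xi^\sharp)$ are lines through the point
$$\mathcal O(-i)+\mathcal O(-n)/\chi(\mathcal O(-n)),$$
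and this point tends to $\mathcal O(-i)$. By (A1), $s$ is strictly monotone along every admissible graph. It is increasing because $s(\mathcal O(x_0))=x_0$, whereas $s(\mathcal O^\sharp)\to0$.

For $N\gg0$, define $\mathfrak S_N\Gamma$ as follows. Start with the segment from $\mathcal O(x_0)$ to $M_N$. Then, for each $n>N$, follow the arc $\{M_d:n-1\le d\le n+x_0\}$, the path $S_n\Gamma$, and the segment from $M_n-\mathcal O$ to $M_n$.

This path is admissible. Condition (A2) is proved as in Lemma 3.1. The first segment lies in $\nabla$, so it satisfies (A1). Uniformly on $\nabla$, the Jacobian of $S_n$ is entrywise asymptotic to
$$\frac1{An^3}\begin{pmatrix}2&6/n\\ n/2&2\end{pmatrix}.\tag8$$
The gradients of admissible graphs are uniformly bounded below, so both coordinates increase along $S_n\Gamma$. They also increase along the remaining arcs and segments. This gives (A1).

Suppose $\Gamma$ is a bound, and let $E$ be a minimal counterexample to $\mathfrak S_N\Gamma$. As in Proposition 3.4, $\chi(E)\le0$, and $E[1]$ is semistable on its walls passing above $\mathcal O$. Define $d$ as before. If $n+x_0\le d<n$ for some $n>N$, then (6) gives a contradiction.

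For the other values of $d$, let these walls tend to the line through $\mathcal O$. In the limit, (T4) reads $4e^2-6cf\ge0$. Together with $\chi(E)\le0$, this gives
$$1+\mu(E)(Ad^2+Bd+C)\le0 .$$
There are three ranges to consider.

* If $d\ge N$, then $\Pi(E)$ is at or beyond the point $M_d$ of the graph.
* If $C/(AN)\le d<N$, then $\Pi(E)$ is to the left of $M_N$ and no higher than it. So it is below the first segment.
* If $d<C/(AN)$, then $\mu(E)\le-\epsilon$ for some $\epsilon>0$ independent of $N$, since $d\ge-1$. For $N\gg0$, the first segment is on or above the parabola at such slopes.

Each case is a contradiction. So all the iterates $\mathfrak S_N^k\Gamma_0$ are admissible bounds.

### 5.2. The bundles

We need a replacement for 1-regularity. Choose the first seven terms of a resolution of the ideal of the diagonal by sums of line bundles $\mathcal O(-a)\boxtimes\mathcal O(-a)$, with $a\le N_0$. Suppose a bundle $F$ has $H^{>0}(F(j))=0$ for $j\ge N_0$. For $n\gg0$, independently of $F$, the bundle $F(n)$ is globally generated by Castelnuovo–Mumford regularity. The resolution and Kodaira vanishing then give $H^{>0}((S_nF)(j))=0$ for $j\ge N_0$.

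After enlarging $N$, this supplies every vanishing used in Proposition 4.2. The proof of that proposition first applies to $M_d$, with $\mathcal O(d)$ in place of $F(n)$ and (T4) in place of Proposition 3.3. It then applies inductively to $S_{n_1}\cdots S_{n_m}M_d$, whose point lies on $\mathfrak S_N^k\Gamma_0$ for all $k>m$. This proves the assertions about bundles in Theorem C.

### 5.3. The singular set

For $k\ge2$, the graph $\mathfrak S_N^k\Gamma_0$ has a concave corner at each $M_d$ with $d>N$ an integer. Its gradient is $d/2$ on the left and strictly smaller on the right. The maps $S_n$ preserve such corners. So the graph of a later iterate has a concave corner at the point of every bundle in Theorem C. The function $x^2/2-\delta(x)$ lies below that graph and touches it there. Hence $\delta$ is not differentiable at any of these slopes.

By (8), there is a $\kappa>0$ such that $S_n$ multiplies horizontal distances along any admissible graph by at least $\rho_n=\kappa n^{-3}$. Since $\sum\rho_n^{1/3}$ diverges, there are a finite set $J$ of integers greater than $N$ and a number $\sigma>1/3$ with $\sum_{n\in J}\rho_n^\sigma=1$.

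The paths $S_n\Gamma$, for $n\in J$, lie over disjoint closed intervals which do not depend on $\Gamma$. So there is an $\epsilon>0$ with the following property. Two words in $J$ which first differ after the common prefix $(n_1,\dots,n_j)$ give slopes at distance at least $\epsilon\rho_{n_1}\cdots\rho_{n_j}$.

Fix $d$, and send each infinite word in $J$ to the lower limit of the slopes of $S_{n_1}\cdots S_{n_m}M_d$. Push forward the product measure with weights $\rho_n^\sigma$. By the separation estimate, an interval of length $t$ has mass $O(t^\sigma)$. The mass distribution principle [Fal, §4.1] shows that the closure of these slopes has Hausdorff dimension at least $\sigma$. This completes the proof of Theorem C. ∎
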